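\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem*{thm-Main}{Theorem~\ref{thm:Main}}
\newtheorem*{thm-Ess}{Theorem~\ref{thm:Ess}}
\newtheorem*{coro-RP}{Corollary~\ref{coro:RP}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sys}{\operatorname{\mathsf{Sys}}}
\newcommand{\Vol}{\operatorname{\mathsf{Vol}}}
\newcommand{\SR}{\operatorname{\mathsf{SR}}}
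\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[On Isosystolic Constants and Torsion]{On Isosystolic Constants and Torsion\\ in the Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed $n$-manifold which is rationally essential, or aspherical, or finitely covered by a manifold of maximal $\bbZ/2$-cup-length whose fundamental group has no element of order two. We prove that every riemannian metric on $M$ satisfies
\[
\Sys(M,g)\leq \big(1+O(n^{-1/3})\big)\sqrt{\frac{4n}{\pi e}}\,\Vol(M,g)^{1/n}.
\]
In high dimensions the systolic ratio of $M$ is therefore exponentially smaller than that of the round $\RP^n$, which is expected to be the extremal essential manifold. For arbitrary essential manifolds we obtain the constant $(4\sqrt n+15)/\sqrt{2\pi e}$, which is asymptotically within a factor $4/\pi$ of the best possible.
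\end{abstract}

\maketitle

\section{Introduction}

The \emph{systole} $\Sys(M,g)$ of a closed riemannian $n$-manifold is the least length of a non-contractible loop, and its \emph{systolic ratio} is
\[
\SR(M,g)=\Sys(M,g)^n/\Vol(M,g).
\]
An upper bound for this ratio that does not depend on $g$ is an \emph{isosystolic constant} for $M$. This article is about the size of such constants when $n$ is large.

\subsection{Essential Manifolds}

Let $\bbA$ be a commutative ring with unit. We call $M$ \emph{$\bbA$-essential} if it is $\bbA$-orientable and its fundamental class has non-zero image in $H_n(\pi_1(M);\bbA)$. We call it \emph{essential} if this holds for some $\bbA$. Gromov \cite{Gromov} proved that essential manifolds have an isosystolic constant depending only on $n$.

A manifold has \emph{maximal cup-length} if some product of $n$ classes in $H^1(M;\bbZ/2)$ is non-zero. For these manifolds Guth \cite{Guth} found the constant $(8n)^n$, and Nakamura \cite{Nakamura} sharpened his argument.

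\begin{thmalpha}[Nakamura]\label{thm:Nakamura}
If a closed $n$-manifold $M$ has a finite cover of maximal cup-length, then $\SR(M,g)\leq n!$ for every metric $g$.
\end{thmalpha}

Such an $M$ is $\bbZ/2$-essential. Indeed, classes of degree one come from the fundamental group, so the cover is $\bbZ/2$-essential, and its class in group homology is the transfer of the class of $M$. Building on work of Papasoglu \cite{Papasoglu}, Nabutovsky \cite{Nabutovsky} obtained a similar bound in general.

\begin{thmalpha}[Nabutovsky]
If $M$ is a closed essential $n$-manifold, then $\SR(M,g)\leq 2^{n-1}n!$ for every metric $g$.
\end{thmalpha}

Both theorems bound $\SR^{1/n}$ by a quantity linear in $n$. For the round metric $g_0$ on real projective space, Stirling's formula gives
\begin{equation}\label{eqn:RP}
\SR(\RP^n,g_0)^{1/n}=\big(1+o(1)\big)\sqrt{\frac{\pi n}{2e}}\approx 0.760\sqrt n .
\end{equation}
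A question going back to \cite{Gromov} is whether $(\RP^n,g_0)$ has the largest systolic ratio of all essential $n$-manifolds. For surfaces it does, by the work of Pu \cite{Pu} and Gromov \cite{Gromov}.

\subsection{Torsion}

Our main result gives a constant below \eqref{eqn:RP} whenever the coefficient ring does not see the torsion of the fundamental group.

\begin{thm-Main}
There is an absolute constant $C$ with the following property. Let $M$ be a closed $n$-manifold with an $\bbA$-essential finite cover $\hat M$, and suppose that the order of every finite subgroup of $\pi_1(\hat M)$ is invertible in $\bbA$. Then every metric $g$ on $M$ satisfies
\[
\Sys(M,g)\leq \big(1+Cn^{-1/3}\big)\sqrt{\frac{4n}{\pi e}}\,\Vol(M,g)^{1/n}.
\]
\end{thm-Main}

Here $\sqrt{4/\pi e}\approx0.684$, so the theorem fails for $\RP^n$ and the hypothesis on torsion cannot be removed. For the manifolds it covers, it answers the question above in all high dimensions.

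\begin{coro-RP}
There is $n_0$ such that, for $n\geq n_0$,
\[
\SR(M,g)\leq 0.91^n\,\SR(\RP^n,g_0)
\]
for every metric $g$ on a closed $n$-manifold $M$ which (i) is $\bbQ$-essential, or (ii) is essential with torsion-free fundamental group, for example aspherical, or (iii) has a finite cover of maximal cup-length whose fundamental group has no element of order two.
\end{coro-RP}

We do not settle the question for the remaining essential manifolds. For them, the first half of the proof gives an explicit bound, which exceeds \eqref{eqn:RP} by a factor $4/\pi+o(1)$.

\begin{thm-Ess}
Every metric $g$ on a closed essential $n$-manifold $M$ satisfies
\[
\Sys(M,g)\leq\frac{4\sqrt n+15}{\sqrt{2\pi e}}\,\Vol(M,g)^{1/n}.
\]
\end{thm-Ess}

This improves Theorem~\ref{thm:Nakamura} in every dimension $n\geq20$, under a weaker hypothesis. We claim no improvement on the constant $n!$ in lower dimensions.

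\subsection{Method}

We use Morse theory on spaces of probability measures in place of minimal hypersurfaces. In \S\ref{sec:Filling} we represent $[M]$ by small Gaussian measures, and fill this cycle by measures which are as concentrated as a Gaussian of the same entropy. In \S\ref{sec:Essential} we show that concentrated measures lift to the universal cover, which proves Theorem~\ref{thm:Ess}. In \S\ref{sec:Torsion} we pass to pairs of random points in the universal cover and gain a further factor of about $2^{n/2}$ in volume.

Several ideas are borrowed. Limiting the Morse index through partial traces of a Hessian is the method of $p$-convexity \cite{Sha}. Spaces of measures filtered by mean distance are studied in \cite{AMMW}. The closest precedent is the topological Figiel--Lindenstrauss--Milman inequality, asked for in \cite{FHV} and proved by Frick, Hosseini and their coauthors; see \cite[\S12.4]{Zhang} for references. As we recall their argument, it also bounds the index of an entropy-like function by a trace. The balance between entropy and variance in Proposition~\ref{prop:Filling} parallels stochastic localization \cite{Eldan}. Proposition~\ref{prop:Doubling} is a homological analogue of the entropy power inequality. It uses the projection argument of Stam and Blachman \cite{Stam}, \cite{Blachman}, and a version of the bumping method of Andreotti and Grauert \cite{AG}.

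\subsection{Conventions}

Manifolds are smooth, closed and connected, and $n\geq2$. Homology is singular homology with coefficients in $\bbA$. Logarithms are natural. Primes on functions defined on a simplex denote derivatives along straight lines.

\section{Filling by Probability Measures}\label{sec:Filling}

In this section we prove a Morse lemma for maxima of smooth functions and apply it to the entropy of measures on $M$. The fundamental group plays no role yet.

\subsection{Maxima of Smooth Functions}

Let $\{E_f\}$ be a family of smooth functions on the interior of a finite-dimensional simplex, indexed by a compact metric space. Assume that their values and derivatives depend continuously on the index $f$ and the point $p$ jointly, and that $E=\max_fE_f$ is bounded below.

A subspace $T$ of the tangent space at $p$ is \emph{descending} if there is a probability measure $c$ on $\{f:E_f(p)=E(p)\}$ such that $E_f'|_T$ is the same for all $f\in\supp c$, and $\int E_f''\,dc$ is negative definite on $T$.

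\begin{lem}[Index Lemma]\label{lem:Index}
Let $-\infty<b<b'\leq\infty$. If no point of $\{E<b'\}$ has a descending subspace of dimension $k$, then $H_i(\{E<b'\},\{E<b\})=0$ for all $i\geq k$.
\end{lem}

\begin{proof}
Let $z$ be a relative $i$-cycle. Choose $b''\in(b,b')$ and $\eps>0$ so that $E\leq b''-3\eps$ on $z$ and $E\leq b-3\eps$ on $\partial z$. In barycentric coordinates put $\Theta=-t\sum_a\log p_a$, with $t>0$ so small that $\Theta\leq\eps$ on $z$. The function $\Theta$ is non-negative and has positive definite Hessian, and $Q=\{E+\Theta\leq b''\}$ is compact.

Fix a probability measure $\lambda$ of full support on the index space, and put
\[
F_\beta=\Theta+\frac1\beta\log\int e^{\beta E_f}\,d\lambda(f).
\]
Then $F_\beta\to E+\Theta$ uniformly on $Q$ as $\beta\to\infty$. If $c_\beta$ is the probability measure proportional to $e^{\beta E_f(p)}d\lambda$, then for each tangent vector $\xi$ at $p$,
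\[
F_\beta''(\xi)=\Theta''(\xi)+\int E_f''(\xi)\,dc_\beta+\beta\Var_{c_\beta}\big(E_f'(\xi)\big).
\]

We claim that for large $\beta$ there is no point of $Q$ at which $F_\beta''\leq0$ on a $k$-dimensional subspace. Otherwise, along a sequence $\beta\to\infty$, the points, the subspaces and the measures $c_\beta$ converge to limits $p$, $T$ and $c$. The measure $c$ is supported where $E_f(p)=E(p)$. The first two terms of the formula stay bounded, so $\Var_c(E_f'(\xi))=0$ for $\xi\in T$. Also $\int E_f''\,dc\leq-\Theta''$ on $T$. Thus $T$ is descending, contrary to the hypothesis.

Fix a large $\beta$ and add a small generic affine function to $F_\beta$. We obtain a Morse function $F$ with $|F-E-\Theta|<\eps$ on $Q$, whose critical points in $Q$ have index less than $k$, and for which $b-\eps$ and $b''-\eps$ are regular values. The compact sets
\[
Q_1=Q\cap\{F\leq b-\eps\},\qquad Q_2=Q\cap\{F\leq b''-\eps\}
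\]
lie in the interior of $Q$. By Morse theory \cite[\S3]{Milnor}, $Q_2$ is obtained from $Q_1$, up to homotopy, by attaching cells of dimension less than $k$. Hence $H_i(Q_2,Q_1)=0$. Since $z$ is a cycle of $(Q_2,Q_1)$, and $Q_2\subset\{E<b'\}$ and $Q_1\subset\{E<b\}$, its class vanishes.
\end{proof}

\subsection{Entropy and Spread}

A \emph{discretization} of $(M,g)$ is a finite partition of $M$ into Borel cells of positive volume, with one point chosen in each cell. Let $A$ be the set of chosen points, with the distance $d$ of $M$. Let $w_a$ be the volume of the cell of $a$, and let $\Delta(A)$ be the simplex of probability measures on $A$. For $p\in\Delta(A)$ put
\begin{align*}
S(p)&=-\sum_ap_a\log\frac{p_a}{w_a}, &
v(p)&=\max\{\Var_pf: f\text{ is $1$-Lipschitz}\},\\
\delta(p)&=\sum_{a,a'}p_ap_{a'}\,d(a,a'), &
\Lambda(p)&=\max\big\{v(p),\ \delta(p)^2/4n\big\}.
\end{align*}
These functions are continuous. By Jensen's inequality, $S\leq\log\Vol(M,g)$.

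\begin{prop}\label{prop:Filling}
Let $M$ be $\bbA$-orientable and let $\eps>0$. There are a discretization $A$ and a continuous map
\[
j:M\to W:=\big\{p\in\Delta(A):\big(2\pi e\,\Lambda(p)\big)^{n/2}<e^{S(p)+\eps}\big\}
\]
such that each $j(x)$ is supported within distance $\eps$ of $x$, and $j_*[M]=0$ in $H_n(W)$.
\end{prop}

\begin{proof}
We first construct $j$. Let $\eps'>0$ be small. Under the standard Gaussian measure on $\bbR^n$, every $1$-Lipschitz function has variance at most $1$, by the Gaussian Poincar\'e inequality. Its entropy is $\frac n2\log 2\pi e$, and the mean distance of two independent points is at most $\sqrt{2n}$. Condition this measure on a centered ball so large that these three statements hold up to an error $\eps'$.

Scale the resulting measure by $u>0$, and push it to $M$ by $\exp_x$. This defines measures $\mu_x$ whose densities depend continuously on $x$ in $L^1$. For small $u$, all the exponential maps are $(1+\eps')$-bi-Lipschitz on the support. Choose a discretization with cells of diameter at most $\eps'u$, and let $j(x)_a$ be the $\mu_x$-measure of the cell of $a$. Averaging a density over cells does not lower its entropy. Moving points by at most $\eps'u$ changes the standard deviation of a $1$-Lipschitz function by at most $\eps'u$, and every such function on $A$ extends to $M$. Therefore
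\[
\Lambda(j(x))\leq\big(1+O(\eps')\big)u^2,\qquad S(j(x))\geq\tfrac n2\log(2\pi eu^2)-O(\eps'),
\]
with constants depending only on $n$. For small $\eps'$ and $u$ we have $j(M)\subset W$, and the supports are as required.

Next we fill the cycle. Fix $a_0\in A$ and $t>0$. Consider the family consisting of
\[
E_f=\tfrac n2\log(\Var_pf+t)-S
\]
for all $1$-Lipschitz $f$ with $f(a_0)=0$, together with one more member,
\[
E_*=\tfrac n2\log(\delta^2/4n+t)-S.
\]
Its maximum is $E=\frac n2\log(\Lambda+t)-S$, which is continuous on the closed simplex. Put $b=\eps-\frac n2\log2\pi e$. Then $\{E<b\}\subset W$, and $j(M)\subset\{E<b\}$ if $t$ is small. A short homotopy in $\{E<b\}$ moves $j$ into the interior of the simplex. That interior is contractible. So by Lemma~\ref{lem:Index}, with $b'=\infty$, it suffices to show that there is no descending subspace of dimension $n+1$.

Suppose that $T$ is one, at a point $p$ and with measure $c$. Put $\ell=\Lambda(p)+t$. For the indices in $\supp c$, the arguments of the logarithms all equal $\ell$ and have a common derivative on $T$. Choose an $n$-dimensional subspace of $T$ on which this derivative vanishes. Write tangent vectors as $\phi p$, where $\phi$ has mean zero in $L^2(p)$, and take an orthonormal basis $\phi_1,\dots,\phi_n$ of this subspace. With $d_a=d(a,\cdot)$ we have
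\[
S''(\phi)=-\|\phi\|^2,\quad (\Var f)''(\phi)=-2\langle f,\phi\rangle^2,\quad \delta''(\phi)=2\sum_ap_a\,\phi(a)\langle d_a,\phi\rangle .
\]
For a function $f\in\supp c$, Bessel's inequality gives
\[
\sum_iE_f''(\phi_i)=n-\frac n\ell\sum_i\langle f,\phi_i\rangle^2\geq n-\frac n\ell\Var_pf\geq0 .
\]
Since each $d_a$ is $1$-Lipschitz, the Cauchy--Schwarz and Bessel inequalities give
\[
\Big|\sum_i\delta''(\phi_i)\Big|\leq2\Big(\sum_{a,i}p_a\phi_i(a)^2\Big)^{1/2}\Big(\sum_{a,i}p_a\langle d_a,\phi_i\rangle^2\Big)^{1/2}\leq2\sqrt{n\ell}.
\]
Moreover $\delta\leq2\sqrt{n\ell}$ and $(\delta^2)''\geq2\delta\delta''$. So if $*\in\supp c$, then
\[
\sum_iE_*''(\phi_i)\geq n+\frac{\delta}{4\ell}\sum_i\delta''(\phi_i)\geq0 .
\]
Thus $\int E_f''\,dc$ has non-negative trace on a non-zero subspace of $T$, a contradiction.
\end{proof}

\section{Essential Manifolds}\label{sec:Essential}

In this section we show that, when the systole is large, the universal covering of $M$ extends over the measures with $\Lambda\leq1$. These measures may have full support, so their lifts are chosen by a majority rule.

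\subsection{Sheets}\label{ssec:Sheets}

Fix $\kappa\geq5/2$, and put $\eta=\kappa^{-2}<1/6$ and $r=2\sqrt n+2\kappa$. Scale the metric so that
\begin{equation}\label{eqn:Scale}
\Sys(M,g)=4\sqrt n+6\kappa=2r+2\kappa .
\end{equation}
Let $A$ be a discretization, and let $X$ be its preimage in the universal cover $\tilde M$. A bar denotes projection from $X$ to $A$. Put
\[
\cP=\{p\in\Delta(A):\Lambda(p)\leq1\},\qquad N(x)=\{y\in X:d(x,y)<r\}.
\]
Each $N(x)$ projects injectively. For $p\in\Delta(A)$, let $\tilde p$ be the measure on $X$ that gives $y$ the mass $p_{\bar y}$.

\begin{lem}[Lifting Lemma]\label{lem:Lifting}
To each $p\in\cP$ one can assign a collection of non-empty subsets of $X$, called its \emph{sheets}, with the following properties.
\begin{enumerate}
\item Each sheet projects injectively to $A$, and $\pi_1(M)$ permutes the sheets of $p$ freely and transitively.
\item If $q\in\cP$ is close enough to $p$, each sheet of $p$ lies in exactly one sheet of $q$. These inclusions make the set $\tilde\cP$ of pairs $(p,K)$, with $K$ a sheet of $p$, a principal $\pi_1(M)$-covering of $\cP$.
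\item Let $\cP_0$ be the set of $p\in\cP$ such that $\tilde p(K\cap N(x))\geq1-3\eta$ for every sheet $K$ and every $x\in K$. Then $\cP_0$ is open and closed in $\cP$.
\item If $j:M\to\Delta(A)$ is continuous and each $j(x)$ is supported within distance $1/2$ of $x$, then $j(M)\subset\cP_0\cap\{\Lambda<1\}$, and $j$ lifts to an equivariant map $\tilde M\to\tilde\cP$.
\end{enumerate}
\end{lem}

\begin{proof}
Distinct lifts of a point are at least $2r+2\kappa$ apart. This gives the first two of the following facts.
\begin{enumerate}
\item[(a)] If $d(x,x')\leq2\kappa$, $y\in N(x)$, $y'\in N(x')$ and $\bar y=\bar y'$, then $y=y'$.
\item[(b)] If $y,y'\in N(x)$ and $d(\bar y,\bar y')\leq2\kappa$, then $d(y,y')\leq2\kappa$.
\item[(c)] If $p\in\cP$ and $U,U'\subset A$ are at least $2\kappa$ apart, then $\min\{p(U),p(U')\}\leq\eta/2$.
\end{enumerate}
For (c), the variance of $d(U,\cdot)$ is at most $1$ and at least $2\kappa^2\min\{p(U),p(U')\}$.

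Fix $p\in\cP$. Call $a\in A$, and each of its lifts, \emph{central} if $\sum_{a'}p_{a'}d(a,a')<2\sqrt n+\kappa$. This sum is a $1$-Lipschitz function of $a$ with mean $\delta(p)\leq2\sqrt n$. By Chebyshev's inequality, the central points of $A$ have measure at least $1-\eta$, and $\tilde p(N(x))\geq1-\eta$ for each central $x\in X$.

Let $x,x'$ be central. The points of $A$ that have a lift in $N(x)$ and a lift in $N(x')$ have measure at least $1-2\eta$. Divide them according to whether the two lifts coincide. The two parts are more than $2\kappa$ apart. Otherwise (b) would give two distinct lifts of one point within $2\kappa$ of a point of $N(x)\cap N(x')$, contrary to \eqref{eqn:Scale}. So by (c),
\[
\tilde p\big(N(x)\cap N(x')\big)\leq\eta/2\qquad\text{or}\qquad\tilde p\big(N(x)\cap N(x')\big)\geq1-5\eta/2 .
\]
Write $x\sim x'$ in the second case, that is, when the intersection has measure more than $1/2$. As $1-5\eta>\eta/2$, this is an equivalence relation on central points. It is invariant under $\pi_1(M)$. Distinct lifts of a point are inequivalent, so each class projects injectively and has trivial stabilizer. By (a), central points at distance at most $2\kappa$ are equivalent.

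The projections of the classes therefore partition the central points of $A$ into parts that are pairwise more than $2\kappa$ apart. If every part had measure at most $\eta/2$, some union of parts would have measure in $(\eta/2,\eta]$, and the other parts would have total measure at least $1-2\eta$. This contradicts (c). So some part has measure more than $\eta/2$, and by (c) its measure is at least $1-3\eta/2$. Define the sheets of $p$ to be the classes of measure more than $1/2$. Then (1) holds.

A sheet $K$ is finite. That its points are central, that they are equivalent, and that it has measure more than $1/2$ are open conditions on $p$. Hence $K$ lies in a unique sheet of each nearby $q$. These inclusions are equivariant and compatible with one another, which gives (2).

Let $K$ be a sheet, let $K^c$ be the union of the other sheets, and let $x\in K$. The sets $N(x)\cap K$ and $N(x)\cap K^c$ have total measure at least $1-5\eta/2$. By (b), their projections are more than $2\kappa$ apart. So one of them has measure at most $\eta/2$, and the other has measure at least $1-3\eta>1/2$. The alternative is the same for all $x\in K$, since $1-3\eta-5\eta/2>\eta/2$, and the same for all sheets by equivariance. Both sets can only grow when $p$ is replaced by a nearby $q$, so each alternative is an open condition. This proves (3).

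In (4) we have $v(j(x))\leq1/4$ and $\delta(j(x))\leq1$, so $\Lambda(j(x))<1$. Let $\tilde x$ be a lift of $x$. The points of $X$ within distance $1$ of $\tilde x$ are central for $j(x)$, they are equivalent, and their total measure is $1$. So they lie in a sheet, and $j(x)\in\cP_0$. Sending $\tilde x$ to this sheet gives the required lift.
\end{proof}

\subsection{The Inequality}

A principal $\Gamma$-covering of a space $Y$ determines a \emph{classifying homomorphism} $H_n(Y)\to H_n(\Gamma)$, which is natural under pull-back.

\begin{thm}\label{thm:Ess}
Every metric $g$ on a closed essential $n$-manifold $M$ satisfies
\[
\Sys(M,g)\leq\frac{4\sqrt n+15}{\sqrt{2\pi e}}\,\Vol(M,g)^{1/n}.
\]
\end{thm}

\begin{proof}
Take $\kappa=5/2$ in \eqref{eqn:Scale}. If the inequality fails, then $e^\eps\Vol(M,g)\leq(2\pi e)^{n/2}$ for some $\eps\in(0,1/2)$. Take $A$, $W$ and $j$ from Proposition~\ref{prop:Filling}. Since $S\leq\log\Vol(M,g)$, we have $W\subset\cP$, and so $j_*[M]=0$ in $H_n(\cP)$. By Lemma~\ref{lem:Lifting}, the classifying homomorphism of $M$ factors through $j_*$. Hence $M$ is not essential.
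\end{proof}

\section{Invertible Torsion}\label{sec:Torsion}

In $\bbR^n$, the difference of two independent copies of a random vector has entropy at least $\frac n2\log2$ more than the vector itself. In this section we prove a counterpart of this fact for cycles in group homology, and deduce the main theorem.

\subsection{Couplings}

Let a group $\Gamma$ act freely on a countable set $X$, and suppose that the orders of its finite subgroups are invertible in $\bbA$. Fix a $\Gamma$-invariant function $w:X\times X\to(0,\infty)$ and a number $V$ with
\[
\sum_yw(x,y)\leq V\qquad\text{for all }x\in X .
\]

A \emph{coupling} is a finitely supported symmetric probability measure $\Pi$ on $X\times X$. We write $\mu$ for its marginal. Its \emph{rows} are the probability measures $\Pi(x,\cdot)/\mu(x)$, for $\mu(x)>0$. Put
\[
H(\Pi)=-\sum_{x,y}\Pi(x,y)\log\frac{\Pi(x,y)}{\mu(x)\,w(x,y)} .
\]
This conditional entropy is concave in $\Pi$, and $H\leq\log V$ by Jensen's inequality. Let $s(\Pi)\in[0,1]$ be the least non-negative number such that
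\[
\Cov_\Pi\big(f(x),f(y)\big)\leq s(\Pi)\Var_\mu f\qquad\text{for all }f:X\to\bbR .
\]

For finite $B\subset X$, the couplings supported in $B\times B$ form a simplex $\cC_B$. Let $\cC$ be the union of these simplices. By a singular simplex in $\cC$ we mean one in some $\cC_B$. The chain complex $C_*(\cC)$ is a resolution of $\bbA$, because $\cC$ is convex. The stabilizer of a singular simplex preserves a non-empty finite subset of $X$, so it is finite and its order is invertible. The resolution is therefore projective over $\bbA\Gamma$, and the complex of coinvariants $C_*(\cC)_\Gamma$ computes $H_*(\Gamma)$. By the uniqueness of chain maps into a resolution \cite[I.7]{Brown}, an equivariant map from a principal $\Gamma$-covering to $\cC$ induces the classifying homomorphism.

For a function $F$ on $\cC$, let $C(F)\subset C_*(\cC)$ be the subcomplex spanned by the singular simplices on which $\sup F<0$.

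At an interior point of $\cC_B$ we write a tangent vector as $\psi\Pi$, and its marginal as $\phi\mu$. Thus $\psi$ is symmetric with mean zero, and $\phi(x)$ is its conditional expectation given $x$. Their norms are taken in $L^2(\Pi)$ and $L^2(\mu)$.

\begin{lem}\label{lem:Vanishing}
Let $n\geq4$, $s_1<1$ and $\tau=(1-s_1)/2n$. Let $\Psi$ be a function on $\cC$ which is continuous on each $\cC_B$ and smooth on its interior, with $\Psi''\geq-\tau\|\phi\|^2$. Put
\[
F=\tfrac{n-3}2\log(1+s)-H+\Psi,
\]
and suppose that $s\leq s_1$ wherever $F<0$. Then $H_i(C(F))=0$ for $i\geq n-1$.
\end{lem}

\begin{proof}
A cycle of $C(F)$ lies in some $\cC_B$ with $|B|\geq2$. We first move it into the interior. Replace each of the two coordinates independently, with probability $t$, by a uniform point of $B$. This multiplies $\Cov(f(x),f(y))$ by $(1-t)^2$, and the new variance of $f$ is at least $1-t$ times the old one. So $s$ does not increase. The other terms of $F$ are uniformly continuous on $\cC_B$, so for small $t$ this homotopy stays in $C(F)$.

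On the interior of $\cC_B$, put $s_f=\Cov_\Pi(f(x),f(y))/\Var_\mu f>-1$ for the functions $f$ on $B$ with $\sum f=0$ and $\sum f^2=1$. Add one more index, with $s_*=0$. Then $F$ is the maximum of the functions
\[
E_f=\tfrac{n-3}2\log(1+s_f)-H+\Psi .
\]
By Lemma~\ref{lem:Index}, with $b'=0$ and $b$ below the infimum of $F$, it suffices to exclude descending subspaces of dimension $n-1$ at points where $F<0$.

Suppose there is one, with measure $c$. It contains a subspace $T$ of dimension $n-2$ on which $s_f'=0$ for all $f\in\supp c$. Put $\sigma=(1-s)/(1+s)$, so that $\sigma\geq n\tau$. By the symmetry of $\psi$ and the definition of $s$,
\[
2\|\phi\|^2=\int\psi(x,y)\big(\phi(x)+\phi(y)\big)\,d\Pi\leq\|\psi\|\sqrt{2(1+s)}\,\|\phi\| .
\]
It follows that
\[
-H''=\|\psi\|^2-\|\phi\|^2\geq\sigma\|\phi\|^2 .
\]
The quantity $(1-s_f)\Var_\mu f=\frac12\int(f(x)-f(y))^2\,d\Pi$ is linear in $\Pi$. Differentiating it twice along $T$ gives $s_f''=-2(1-s)\langle f,\phi\rangle^2/\Var_\mu f$ for $f\in\supp c$. Hence, on $T$,
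\[
E_f''\geq(\sigma-\tau)\|\phi\|^2-(n-3)\,\sigma\,\frac{\langle f,\phi\rangle^2}{\Var_\mu f},
\]
where the last term is absent for the index $*$.

The right side vanishes when $\phi=0$. Since $T$ is descending, the map $\psi\mapsto\phi$ is injective on $T$. Choose a basis of $T$ whose images are orthonormal. By Bessel's inequality, the sum of $E_f''$ over this basis is at least
\[
(n-2)(\sigma-\tau)-(n-3)\sigma=\sigma-(n-2)\tau\geq0
\]
for every $f\in\supp c$. This is a contradiction.
\end{proof}

\subsection{An Entropy Power Inequality for Cycles}

We now make Lemma~\ref{lem:Vanishing} equivariant. We lower a cycle in small steps, each of which takes place on a disjoint union of regions with finite stabilizers.

\begin{prop}\label{prop:Doubling}
Let $n\geq4$. Suppose that a non-zero class in $H_n(\Gamma)$ is represented by a cycle $z$ of $C_*(\cC)_\Gamma$ on which $H\geq H_0$ and $s\leq s_0$. Then
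\[
\log V\geq H_0+\frac{n-3}2\log\frac2{1+s_0}.
\]
\end{prop}

\begin{proof}
Suppose not. Choose $b$ with
\[
\tfrac{n-3}2\log(1+s_0)-H_0<b<\tfrac{n-3}2\log2-\log V .
\]
Define $s_1<1$ by $\frac{n-3}2\log(1+s_1)=b+\log V$, and put $\tau=(1-s_1)/2n$. The Shannon entropy $h=-\sum_x\mu(x)\log\mu(x)$ satisfies $h\geq-\log\max\mu\geq0$ and $h''=-\|\phi\|^2$. Choose $t\in(0,\tau/2]$ so small that $z$ lies in $C(F)_\Gamma$, where
\[
F=\tfrac{n-3}2\log(1+s)-H+th-b .
\]
The function $F$ is $\Gamma$-invariant and bounded below. Wherever $F<0$ we have $s<s_1$ and $th<b+\log V$. So there is $\alpha>0$ such that $\max\mu>2\alpha$ wherever $F<0$.

Take an integer $m>1/\alpha$ and disjoint open intervals $J_1,\dots,J_m$ in $(\alpha,2\alpha)$, with midpoints $a_k$. Let $\theta_k:\bbR\to[0,1]$ be smooth, equal to $1$ outside $J_k$, and equal to $0$ on an open interval $J_k'$ around $a_k$. Define invariant functions
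\[
\chi_k=\prod_{x\in X}\theta_k(\mu(x)).
\]
At most $1/\alpha$ values of $\mu$ exceed $\alpha$. So some $J_k$ contains none of them, and $\sum_k\chi_k\geq1$. For the same reason, and because $|\phi(x)\mu(x)|\leq\|\phi\|$, we have $|\chi_k''|\leq C_1\|\phi\|^2$ on every $\cC_B$, with $C_1>0$ independent of $B$. Put $\eps=\tau/(2mC_1)$. For a constant $u\geq0$, put
\[
F_k=F+u+\eps(\chi_1+\dots+\chi_k),\qquad0\leq k\leq m .
\]
Lemma~\ref{lem:Vanishing} applies to every $F_k$.

We claim that $H_n(C(F_k)_\Gamma)\to H_n(C(F_{k-1})_\Gamma)$ is onto. The invariant open sets
\[
O_0=\{\mu(x)\in J_k'\text{ for some }x\},\qquad O_1=\{\mu(x)\neq a_k\text{ for all }x\}
\]
cover $\cC$. Let $C'(\cdot)\subset C(\cdot)$ be spanned by the simplices that lie in one of them. The subdivision argument of \cite[Prop.~2.21]{Hatcher} is equivariant and does not enlarge the image of a simplex. So these inclusions are equivariant chain homotopy equivalences. Put $D=C'(F_{k-1})/C'(F_k)$. Lemma~\ref{lem:Vanishing}, in degrees $n$ and $n-1$, gives $H_n(D)=0$.

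Since $F_k=F_{k-1}$ on $O_0$, the complex $D$ has a basis of simplices lying in $O_1$. On each of them the set $Y=\{x:\mu(x)>a_k\}$ is constant and finite. It is non-empty, because $F<0$ there. Thus $D=\bigoplus_YD_Y$ as a complex, and every $H_n(D_Y)$ vanishes. The group $\Gamma$ permutes the summands with finite stabilizers $\Gamma_Y$. So $D_\Gamma$ is the sum of the complexes $(D_Y)_{\Gamma_Y}$, one for each orbit. Taking $\Gamma_Y$-coinvariants is exact, since $|\Gamma_Y|$ is invertible in $\bbA$. Hence $H_n(D_\Gamma)=0$. The sequence $0\to C'(F_k)\to C'(F_{k-1})\to D\to0$ splits equivariantly in each degree, so it stays exact on coinvariants. The claim follows.

Finally, $F_m\geq F+u+\eps$. So if the class of $z$ is represented in $C(F+u)_\Gamma$, it is also represented in $C(F+u+\eps)_\Gamma$. The number $\eps$ does not depend on $u$, and $C(F+u)=0$ for large $u$. Hence the class is zero, a contradiction.
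\end{proof}

\subsection{The Inequality}

It remains to turn the filling of \S\ref{sec:Filling} into a cycle of couplings.

\begin{thm}\label{thm:Main}
There is an absolute constant $C$ with the following property. Let $M$ be a closed $n$-manifold with an $\bbA$-essential finite cover $\hat M$, and suppose that the order of every finite subgroup of $\pi_1(\hat M)$ is invertible in $\bbA$. Then every metric $g$ on $M$ satisfies
\[
\Sys(M,g)\leq \big(1+Cn^{-1/3}\big)\sqrt{\frac{4n}{\pi e}}\,\Vol(M,g)^{1/n}.
\]
\end{thm}

\begin{proof}
If $M$ is not $\bbA$-orientable, then $\hat M$ covers its orientation cover. Passing to the orientation cover does not lower the systole and costs a factor $2^{1/n}$. So we may assume that $M$ is $\bbA$-orientable, and then it is $\bbA$-essential by transfer. By Theorem~\ref{thm:Ess} we may also assume $n\geq3^6$. Use the notation of \S\ref{ssec:Sheets} with $\kappa=n^{1/6}$, so that $\eta=n^{-1/3}\leq1/9$. Put
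\[
\Gamma=\pi_1(\hat M),\qquad V_0=\Vol(M,g),\qquad S_0=\tfrac n2\log(2\pi e)-1 .
\]

\emph{Step 1: a cycle of large entropy.} Apply Proposition~\ref{prop:Filling} with $\eps=1/2$. The open sets $\{\Lambda<1\}$ and $\{S>S_0\}$ cover $W$, and $j(M)$ lies in the first. After subdivision, a cycle in $j(M)$ representing $j_*[M]$ equals $\partial c_1+\partial c_2$, with $c_1$ in the first set and $c_2$ in the second. Then $\partial c_2$ lies in both sets and represents $j_*[M]$ in $\cP$. Let $z$ be its part in the open and closed set $\cP_0$. Since $j(M)\subset\cP_0$, the cycle $z$ represents $j_*[M]$ in $\cP_0$, and $S>S_0$ on its compact support $Z$.

Transfer $z$ to the finite covering $\tilde\cP/\Gamma$ of $\cP$. By Lemma~\ref{lem:Lifting}(4), the resulting cycle $\hat z$ is homologous to the image of $[\hat M]$. So its class in $H_n(\Gamma)$ is non-zero.

\emph{Step 2: the coupling of a sheet.} Put $w(x,y)=w_{\bar y}$ for $y\in N(x)$. These values have sum at most $V_0$ for each $x$, because $N(x)$ projects injectively. Extend $w$ invariantly to all other pairs by positive values so small that we may take $V=2V_0$.

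For $p\in Z$ and a sheet $K$ of $p$, let $\Pi_{p,K}$ be $\tilde p\times\tilde p$ conditioned on the set $\{(x,y)\in K\times K:d(x,y)<r\}$. Each of its rows is supported in $K$. Since $p\in\cP_0$, the row projects to a conditional measure $p(\cdot\,|\,U)$ with $p(U)\geq1-3\eta$. Splitting $p$ into its parts on $U$ and off $U$ gives
\[
S(p)\leq p(U)\,S\big(p(\cdot\,|\,U)\big)+\big(1-p(U)\big)\log V_0+\log2 .
\]
As $H(\Pi_{p,K})$ is an average of the numbers $S(p(\cdot\,|\,U))$, we obtain
\begin{equation}\label{eqn:H0}
H(\Pi_{p,K})\geq H_0:=\log V_0-\frac{\log V_0-S_0+\log2}{1-3\eta}.
\end{equation}

\emph{Step 3: a continuous family.} Cover $Z$ by neighborhoods of finitely many points $p_i\in Z$. Choose them so small that Lemma~\ref{lem:Lifting}(2) applies, and $\|q-p_i\|_1\leq\eta$, for all $q$ in the $i$-th neighborhood. Let $\{\lambda_i\}$ be a subordinate partition of unity. For $q\in Z$ and a sheet $K$ of $q$, put
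\[
\Pi(q,K)=\sum_i\lambda_i(q)\,\Pi_{p_i,K_i},
\]
where $K_i$ is the sheet of $p_i$ contained in $K$. This is a continuous equivariant map from the preimage of $Z$ in $\tilde\cP$ to $\cC$. By concavity, $H\geq H_0$ on its image.

Each row of $\Pi(q,K)$ is a convex combination of rows of the $\Pi_{p_i,K_i}$. So it is supported in $K$, and its projection is within $6\eta+\eta$ of $q$ in $\ell^1$. As $K$ projects injectively, any two rows are within $14\eta$ of each other. The averaging operator defined by the rows therefore multiplies the oscillation of a function on $\supp\mu$ by at most $7\eta$. This operator is self-adjoint on $L^2(\mu)$, and $s$ is either zero or its largest eigenvalue on functions of mean zero. Hence $s\leq7\eta$.

\emph{Step 4: conclusion.} Proposition~\ref{prop:Doubling} applies to the image of $\hat z$, with $V=2V_0$ and $s_0=7\eta$. Together with \eqref{eqn:H0}, it gives
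\[
\log V_0\geq S_0-\log2+(1-3\eta)\Big(\frac{n-3}2\log\frac2{1+7\eta}-\log2\Big)=\frac n2\log(4\pi e)-O(n^{2/3}).
\]
So $V_0^{1/n}\geq\sqrt{4\pi e}\,e^{-O(n^{-1/3})}$, with an absolute implied constant. By \eqref{eqn:Scale}, $\Sys(M,g)=4\sqrt n\,(1+\frac32n^{-1/3})$. The theorem follows.
\end{proof}

\section{Comparison with Real Projective Spaces}

We finish by comparing our constants with \eqref{eqn:RP}.

\begin{coro}\label{coro:RP}
There is $n_0$ such that, for $n\geq n_0$,
\[
\SR(M,g)\leq 0.91^n\,\SR(\RP^n,g_0)
\]
for every metric $g$ on a closed $n$-manifold $M$ which (i) is $\bbQ$-essential, or (ii) is essential with torsion-free fundamental group, for example aspherical, or (iii) has a finite cover of maximal cup-length whose fundamental group has no element of order two.
\end{coro}

\begin{proof}
The hypothesis of Theorem~\ref{thm:Main} on finite subgroups is automatic in cases (i) and (ii). In case (iii) the finite subgroups have odd order, so it holds with $\bbA=\bbZ/2$. The ratio of the constant in Theorem~\ref{thm:Main} to \eqref{eqn:RP} tends to $\sqrt8/\pi<0.91$.
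\end{proof}

\begin{rem}
The value of $n_0$ given by the proof is large, and we have not optimized it. The theorem also restricts any manifold that could compete with $\RP^n$. Suppose that $M$ is orientable, $n\geq n_0$, and some metric on $M$ violates the inequality of Corollary~\ref{coro:RP}. Let $\bbA$ be $\bbZ$ with the orders of the torsion elements of $\pi_1(M)$ inverted. Then $M$ is not $\bbA$-essential. So its class in $H_n(\pi_1(M);\bbZ)$ has finite order, and every prime dividing that order is the order of an element of $\pi_1(M)$. For such classes, when they are non-zero, our argument gives only Theorem~\ref{thm:Ess}, and it does not remove the factor $4/\pi$.
\end{rem}

\end{document}
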